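\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\nc}{\newcommand}
\nc{\C}{\mathbb{C}}
\nc{\Z}{\mathbb{Z}}
\nc{\fg}{\mathfrak g}
\nc{\fh}{\mathfrak h}
\nc{\fl}{\mathfrak l}
\nc{\fm}{\mathfrak m}
\nc{\fa}{\mathfrak a}
\nc{\fz}{\mathfrak z}
\nc{\fgl}{\mathfrak{gl}}
\nc{\fsl}{\mathfrak{sl}}
\nc{\fso}{\mathfrak{so}}
\nc{\fsp}{\mathfrak{sp}}
\nc{\cA}{\mathcal A}
\nc{\cF}{\mathcal F}
\nc{\cM}{\mathcal M}
\nc{\cN}{\mathcal N}
\nc{\cT}{\mathcal T}
\nc{\cV}{\mathcal V}
\nc{\cW}{\mathcal W}
\nc{\bC}{\mathbf C}
\nc{\vac}{|0\rangle}
\nc{\DS}{\operatorname{DS}}
\nc{\Ker}{\operatorname{Ker}}
\nc{\im}{\operatorname{Im}}
\nc{\tr}{\operatorname{tr}}
\nc{\str}{\operatorname{str}}
\nc{\ad}{\operatorname{ad}}
\nc{\ch}{\operatorname{ch}}
\nc{\ev}{\operatorname{ev}}
\nc{\Sym}{\operatorname{Sym}}
\nc{\Dec}{\operatorname{Dec}}
\newenvironment{thm}[1]{\label{#1}{\bf Theorem.\ }\em}{\par}
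\newenvironment{prop}[1]{\label{#1}{\bf Proposition.\ }\em}{\par}
\newenvironment{lem}[1]{\label{#1}{\bf Lemma.\ }\em}{\par}
\newenvironment{cor}[1]{\label{#1}{\bf Corollary.\ }\em}{\par}

\begin{document}
\setcounter{section}{-1}

\title{On DS functor and the vertex algebras of $\cN=4$ gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We apply the Duflo--Serganova functor to the vertex algebra $\cV(\fg)$ of $\cN=4$ supersymmetric Yang--Mills theory. We prove the conjecture of Beem, Lemos, Liendo, Peelaers, Rastelli and van Rees on its strong generators in types $A$, $B$, $C$. For every reductive $\fg$ we show that $\cV(\fg)$ is simple, is generated by the superconformal currents and the invariant polynomials, and depends only on the Weyl group.
\end{abstract}
\maketitle

\section{Introduction}
Let $\fg$ be a complex reductive Lie algebra with adjoint group $G$. The affinization of $\fg$ acts on the $\fg$-valued $\beta\gamma$-system at twice the critical level, so the relative semi-infinite cohomology $\cV(\fg)$ of this system is defined. The vertex superalgebra $\cV(\fg)$ was attached in~\cite{BLL} to the four-dimensional $\cN=4$ Yang--Mills theory with gauge algebra $\fg$. It contains the currents of the small $\cN=4$ superconformal algebra. It also contains $\C[\fg]^G$, and each homogeneous invariant $\phi$ gives rise to a finite set of fields, its {\em short multiplet} $\cM(\phi)$.

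It was conjectured in~\cite{BLL}, \S~5.3 that $\cV(\fg)$ is the $\cN=4$ W-algebra generated by the basic invariants $\phi_1,\ldots,\phi_r$. In the usual sense of the term W-algebra, this means that $\cM(\phi_1),\ldots,\cM(\phi_r)$ strongly generate $\cV(\fg)$. In addition, $S$-duality predicts that $\cV(\fg)$ does not change when $\fg$ is replaced by its Langlands dual. These statements concern all cohomological degrees, so they cannot be read off from the Euler characteristic.

The conjecture was checked in low weights in~\cite{BLL} and~\cite{CLW}. Bonetti, Meneghelli and Rastelli~\cite{BMR}, extending a construction of Adamovi\'c~\cite{A}, proposed free field models for $\cV(\fg)$ which depend only on the Weyl group. They found that further strong generators are needed in type $D_4$. Arakawa, Kuwabara and M\"oller~\cite{AKM} constructed from the Hilbert scheme of the plane a quasi-lisse vertex algebra with the properties expected of $\cV(\fsl_N)$. The Hodge theory of the complexes which define such algebras is studied in~\cite{BG}. We are not aware of an earlier proof of the conjecture for any simple $\fg$ of rank greater than one.

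We prove the conjecture for $\fsl_N$, $\fso_{2n+1}$ and $\fsp_{2n}$ of all ranks, see Theorem~\ref{thmstrong}. For an arbitrary reductive $\fg$ we prove that $\cV(\fg)$ is simple and is generated, as a vertex algebra, by the $\cN=4$ currents and $\C[\fg]^G$, see Theorem~\ref{thmgen}. We also prove that $\cV(\fg)$ depends only on the Weyl group, see Theorem~\ref{thmdual}. In particular,
$$\cV(\fso_{2n+1})\cong\cV(\fsp_{2n}).$$
We do not determine strong generators in types $D$, $E$, $F$, $G$, and we do not compute the associated variety.

The method has parallels in the work of Gorelik and Serganova~\cite{GS}. They extended the functor $\DS_x=\Ker x/\im x$ of~\cite{DS} to vertex superalgebras, used it to lower the rank of an affine vertex superalgebra, and excluded unwanted subquotients by integrability. We attach to each semisimple $s\in\fg$ an odd vector $x$ such that $\DS_x$ turns the complex of $\fg$ into the complex of the centralizer of $s$. By induction, the quotient of $\cV(\fg)$ by the expected subalgebra is then supported at the origin of $\fg/\!/G$. Such a quotient would be an integrable $\widehat{\fsl}_2$-module of negative level, so it is zero.

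The induction is modelled on Harish-Chandra's descent. Theorem~\ref{thmgen} may be viewed as a chiral version of the results of Wallach~\cite{W} and Levasseur--Stafford~\cite{LS} on generators of invariant differential operators. A different application of the DS functor to BRST reductions is given in~\cite{ADS}.

Section~\ref{sect1} contains the definition of $\cV(\fg)$ and a lemma on the DS functor for free fields. In Section~\ref{sect2} we carry out the descent to Levi subalgebras, and in Section~\ref{sect3} we deduce Theorem~\ref{thmgen}.

In Section~\ref{sect4} we pass to strong generators. Here the DS functor is used again, now for $\fgl(N+t|t)$ and its orthosymplectic analogues, to map a stable complex to the complex of $\fg$. The stable cohomology is known from cyclic homology, see~\cite{CY}, \cite{CG}, \cite{Z}; the computation we need is in the Appendix.

In Section~\ref{sect5} we embed $\cV(\fg)$ into a free field algebra on the Cartan subalgebra and prove Theorem~\ref{thmdual}. Realizations of this kind were proposed in~\cite{BeMR}.

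\section{Preliminaries}\label{sect1}
We fix a reductive Lie algebra $\fg$ with a nondegenerate invariant symmetric form $(-,-)$. We denote by $G$ the adjoint group and by $\phi_1,\ldots,\phi_r$ algebraically independent homogeneous generators of $\C[\fg]^G$. Gradients are taken with respect to $(-,-)$. All vertex algebras are superalgebras, their ideals are $\Z_2$-graded, and $\partial$ is the translation operator.

\subsection{Generators}\label{dec}
A subset of a vertex algebra $V$ {\em generates} $V$ if it lies in no proper vertex subalgebra. It {\em strongly generates} $V$ if $V$ is spanned by the vectors $a^1_{(-n_1)}\cdots a^k_{(-n_k)}\vac$ with $a^i$ in this subset and $n_i\geq 1$.

Suppose that $V=\C\vac\oplus V_{>0}$ is graded by $\frac12\Z_{\geq0}$. Let $\Dec V$ be the span of the vectors $\partial a$ and $a_{(-1)}b$ with $a,b\in V_{>0}$. A graded subspace $U\subset V_{>0}$ strongly generates $V$ if and only if $V_{>0}=U+\Dec V$, see~\cite{KL}.

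\subsection{The algebra $\cV(\fg)$}\label{defV}
Let $\cF(\fg)$ be the free field algebra generated by even $\fg$-valued fields $X,Y$ and odd $\fg$-valued fields $b,c$. Writing $X_u=(u,X)$ and so on, the nonzero operator products are
$$Y_u(z)X_v(w)\sim\frac{(u,v)}{z-w},\qquad b_u(z)c_v(w)\sim\frac{(u,v)}{z-w}.$$
We identify $\cF(\fg)$ with the supercommutative polynomial algebra in the generators and their derivatives. The field of a monomial is the normally ordered product, and operator products are given by Wick's theorem.

Set $j=(Y,[c,X])+\frac12(b,[c,c])$ and $Q=j_{(0)}$. One has $Q^2=0$ and
\begin{equation}\label{eqQ}
QX=[c,X],\quad QY=[c,Y],\quad Qc=\tfrac12[c,c],\quad Qb=[X,Y]+[c,b].
\end{equation}
Let $C=C(\fg)$ be the space of $G$-invariant vectors which do not involve the undifferentiated $c$. This is a $Q$-stable vertex subalgebra, the relative semi-infinite complex, see~\cite{FGZ}, \cite{BLL}. We set
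$$Z=\Ker_C Q,\qquad \cV=\cV(\fg)=Z/QC.$$
Rescaling the form on a simple $\fg$ amounts to rescaling $Q$ and does not change $\cV$.

\subsection{Gradings}
We use three gradings:
$$\begin{array}{l|ccccc}
&X&Y&b&c&\partial\\ \hline
\text{weight}&1/2&1/2&1&0&1\\
\text{charge}&1&-1&0&0&0\\
\text{depth}&0&1&1&0&1
\end{array}$$
Thus depth is weight minus half of the charge. The differential $Q$ preserves all three, and the weight spaces of $C$ are finite-dimensional. In $C_n$, $Z_n$, $\cV_n$ and similar notation, the subscript denotes the depth. One has
\begin{equation}\label{eqCn}
C_n=(\C[\fg]\otimes E_n)^G.
\end{equation}
Here $\C[\fg]$ is the ring of polynomials in $X$, and $E_n$ is the finite-dimensional space of polynomials of depth $n$ in the components of $\partial^{k+1}X$, $\partial^kY$, $\partial^kb$, $\partial^{k+1}c$, $k\geq0$. In particular, $\cV_0=C_0=\C[\fg]^G$.

\subsection{Cocycles}\label{cocycles}
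For each $\phi\in\C[\fg]^G$ the vectors $\phi=\phi(X)$ and $\phi(Y)$ lie in $Z$. So do the $\cN=4$ currents, see~\cite{BLL}, \S~5.3. These are the conformal vector of $\cF(\fg)$ and
$$\begin{array}{c}
e=\frac12(X,X),\qquad h=(X,Y),\qquad f=\frac12(Y,Y),\\[3pt]
S^+=(X,b),\quad S^-=(X,\partial c),\quad \bar S^+=(Y,b),\quad \bar S^-=(Y,\partial c).
\end{array}$$
The weight and the charge are given by modes of the conformal vector and of $h$, so every ideal of $\cV$ is graded. The vectors $e,h,-f$ generate an action of $\widehat{\fsl}_2$ of level $-\frac12\dim\fg$. In particular,
\begin{equation}\label{eqsl2}
[f_{(1)},e_{(-1)}]=h_{(0)}+\tfrac12\dim\fg,\qquad [h_{(0)},e_{(-1)}]=2e_{(-1)}.
\end{equation}

Set $D^{\pm}=\bar S^{\pm}_{(0)}$. The operators $f_{(0)},D^{\pm}$ map generators linearly to generators and their derivatives, so they are derivations of the polynomial algebra as well. One has $f_{(0)}X=Y$, $D^+c=Y$ and
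$$D^+\phi=(\nabla\phi,b),\quad D^-\phi=(\nabla\phi,\partial c),\quad
S^{\pm}=D^{\pm}e,\quad \bar S^{\pm}=f_{(0)}S^{\pm},\quad h=f_{(0)}e.$$

For $\phi$ homogeneous of degree $p\geq1$, let $\cM(\phi)$ be the span of the $4p$ vectors
\begin{equation}\label{eqM}
f_{(0)}^k\phi\ \ (k\leq p),\qquad f_{(0)}^kD^{\pm}\phi\ \ (k\leq p-1),\qquad
f_{(0)}^kD^+D^-\phi\ \ (k\leq p-2),
\end{equation}
where $k\geq0$. Up to total derivatives, these are the components of the short multiplet of $\phi$.

\subsection{Supports}\label{supp}
Write $(\phi_i)_{(-1)}=\phi_i+\nu_i$, where $\phi_i$ stands for multiplication in the polynomial algebra. All modes of $X$ commute with each other, and every term of $\nu_i$ contains an annihilation mode of $X$. Hence the operators $\phi_i,\nu_i$ commute and each $\nu_i$ lowers the degree in $Y$ and its derivatives. On $C_n$ this degree is at most $n$.

We make $C_n$ a module over $A=\C[\phi_1,\ldots,\phi_r]$ by letting $\phi_i$ act as $(\phi_i)_{(-1)}$. This action commutes with $Q$. On the graded space of the filtration by the degree in $Y$ it becomes the usual multiplication. By~(\ref{eqCn}) and Hilbert's theorem, $C_n$ is finitely generated over $A$, and so are $Z_n$ and $\cV_n$.

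Each maximal ideal of $A$ is the ideal $\fa_s$ of invariants vanishing at a semisimple element $s\in\fg$. A finitely generated $A$-module whose localizations at all $\fa_s$, $s\neq0$, vanish is finite-dimensional.

\subsection{DS functor for free fields}
Let $V$ be a vertex algebra and let $x\in V$ be odd with $x_{(0)}^2=0$. As in~\cite{GS}, \S~3, the space $\DS_x(V)=\Ker x_{(0)}/\im x_{(0)}$ inherits the structure of a vertex algebra.

Let $\cF=\cF'\otimes\cF''$ be a tensor product of free field algebras. Denote by $E''$ the span of the generators of $\cF''$ and their derivatives, and by $\pi:\cF\to\cF'$ the linear map which sets $E''$ to zero.

\subsubsection{}
\begin{lem}{lemDS}
Assume that $x_{(0)}\cF'=0$, that $x_{(0)}E''\subset E''$ and that $x_{(0)}$ is acyclic on $E''$.

(i) The map $\pi$ induces an isomorphism of vertex algebras $\DS_x(\cF)\cong\cF'$.

(ii) If $j\in\cF$ is odd and $j_{(0)}$ anticommutes with $x_{(0)}$, then $\pi(j_{(0)}v)=(\pi j)_{(0)}\pi v$ for $v\in\Ker x_{(0)}$.
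\end{lem}
\begin{proof}
As a complex, $\cF=\cF'\otimes\Sym E''$, and the positive symmetric powers of an acyclic complex are acyclic. So the inclusion of $\cF'$, which is a homomorphism of vertex algebras, induces an isomorphism on $\DS_x$. Its inverse is induced by $\pi$. This gives (i).

For (ii) write $v=\pi v+x_{(0)}w$. Since $\pi x_{(0)}=0$, we may assume that $v\in\cF'$. For $j=j'\otimes j''$ one has
$$j_{(0)}(v\otimes\vac)=\pm\sum_{k\geq0}j'_{(k)}v\otimes\partial^kj''/k!.$$
If $j''$ has no constant term, this vector is killed by $\pi$.
\end{proof}

\section{Descent to Levi subalgebras}\label{sect2}
In this section $s\in\fg$ is a fixed semisimple element. Let $L\subset G$ be its centralizer, which is connected and reductive. Let $\fl$ be the centralizer of $s$ in $\fg$, and set $\fm=[s,\fg]=\fl^{\perp}$. The subscript $\fl$ marks the objects of Section~\ref{sect1} built from $\fl$ with the restricted form.

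\subsection{Choice of $x$}
Let $\tau$ be the automorphism of $\cF(\fg)$ which takes $X$ to $X+s$ and fixes $Y,b,c$. It preserves the depth. One has $\tau j=x+j$, where
$$x=(Y,[c,s]).$$
Therefore $\tau Q=(x_{(0)}+Q)\tau$. The operators $x_{(0)}$ and $Q$ have charges $-1$ and $0$, so $x_{(0)}^2=0$ and $x_{(0)}$ anticommutes with $Q$. Explicitly,
$$x_{(0)}X=[c,s],\qquad x_{(0)}b=[s,Y],\qquad x_{(0)}Y=x_{(0)}c=0.$$
Since $\ad s$ is zero on $\fl$ and invertible on $\fm$, Lemma~\ref{lemDS} applies to $\cF(\fg)=\cF(\fl)\otimes\cF(\fm)$. We obtain $\DS_x(\cF(\fg))=\cF(\fl)$ and
\begin{equation}\label{eqpi}
\pi x_{(0)}=0,\qquad \pi Qv=Q_{\fl}\pi v\ \text{ for }v\in\Ker x_{(0)}.
\end{equation}

For $v\in C$ let $v^{(p)}$ be the component of charge $p$ of $\tau v$. Set
$$F^pC=\{v\in C\mid v^{(k)}=0\text{ for }k<p\},\qquad F^pZ=Z\cap F^pC.$$
Then $F^{-n}C_n=C_n$ and $(F^pC)_{(m)}F^qC\subset F^{p+q}C$. For $v\in F^pC$ one has $Qv\in F^{p-1}C$ and
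\begin{equation}\label{eqQp}
(Qv)^{(p-1)}=x_{(0)}v^{(p)},\qquad (Qv)^{(p)}=Q(v^{(p)})+x_{(0)}v^{(p+1)}.
\end{equation}

Let $K=\bigoplus_n(\C[\fl]\otimes E_n)^L\subset\cF(\fg)$, where $\C[\fl]$ is the ring of polynomials in $X_u$, $u\in\fl$. Note that $C(\fl)\subset K$.

\subsection{}
\begin{lem}{lemgr}
(i) The map $v\mapsto v^{(p)}$ identifies $F^pC/F^{p+1}C$ with the component of charge $p$ in $K$.

(ii) The space $K$ is $x_{(0)}$-stable, and $\pi$ identifies its $x_{(0)}$-cohomology with $C(\fl)$.
\end{lem}
\begin{proof}
The orbit $Gs\cong G/L$ is closed and smooth, and its tangent space at $s$ is $\fm$. Let $I\subset\C[\fg]$ be its ideal and let $E$ be a finite-dimensional $G$-module. An element of $(\C[\fg]\otimes E)^G$ vanishes to order at least $k$ at $s$ if and only if it lies in $I^k\otimes E$. Since $G$ is reductive,
$$(I^k\otimes E)^G/(I^{k+1}\otimes E)^G=(I^k/I^{k+1}\otimes E)^G=(\Sym^k(\fg/\fm)^*\otimes E)^L,$$
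and the identification is given by the Taylor term of order $k$ at $s$. Taking for $E$ the charge components of $E_n$, we get (i).

The $\fm$-components of $\partial^{k+1}X$, $\partial^{k+1}c$, $\partial^kb$, $\partial^kY$, $k\geq0$, span an acyclic complex $E'$ with respect to $x_{(0)}$. The space $K$ consists of the $L$-invariant polynomials in $E'$ and the variables of $C(\fl)$. Since $L$ is reductive, (ii) follows as in Lemma~\ref{lemDS}.
\end{proof}

\subsection{Symbols}
Let $v\in F^pZ$. By~(\ref{eqQp}) one has $x_{(0)}v^{(p)}=0$ and $Q(v^{(p)})=-x_{(0)}v^{(p+1)}$. By~(\ref{eqpi}), $\pi v^{(p)}$ is a cocycle in $C(\fl)$. We denote its class by $\sigma_p(v)\in\cV(\fl)$. The map $\sigma_p$ preserves the depth and takes values in charge $p$.

\subsubsection{}
\begin{prop}{propsym}
(i) For $u\in F^pZ$, $v\in F^qZ$ and $m\in\Z$ one has
$$\sigma_{p+q}(u_{(m)}v)=\sigma_p(u)_{(m)}\sigma_q(v).$$

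(ii) If $v\in F^pZ$ and $\sigma_p(v)=0$, then $v\in F^{p+1}Z+QC$.

(iii) One has $\sigma_{-2}(f)=f_{\fl}$. For each homogeneous $\varphi\in\C[\fl]^L$ of degree $p$ there is $\phi\in\C[\fg]^G$ with $\sigma_p(\phi)=\varphi$ and $\sigma_{p-1}(D^{\pm}\phi)=D^{\pm}_{\fl}\varphi$.
\end{prop}
\begin{proof}
Part (i) follows from Lemma~\ref{lemDS} (i).

For (ii) write $\pi v^{(p)}=Q_{\fl}a$ with $a\in C(\fl)$ of charge $p$. By Lemma~\ref{lemgr} (i) there is $\tilde a\in F^pC$ with $\tilde a^{(p)}=a$. Since $x_{(0)}a=0$, formulas~(\ref{eqpi}) and~(\ref{eqQp}) give $Q\tilde a\in F^pC$ and $\pi(Q\tilde a)^{(p)}=Q_{\fl}a$. Replacing $v$ by $v-Q\tilde a$, we may assume that $\pi v^{(p)}=0$. By Lemma~\ref{lemgr} (ii), $v^{(p)}=x_{(0)}w$ for some $w\in K$ of charge $p+1$. Choose $\tilde w\in F^{p+1}C$ with $\tilde w^{(p+1)}=w$. Then $v-Q\tilde w\in F^{p+1}Z$.

In (iii), one has $\tau f=f$ and $\pi f=f_{\fl}$. By Lemma~\ref{lemgr} (i) for $n=0$, there is an invariant $\phi$ whose lowest Taylor term at $s$ is $\varphi$. Then $\nabla\phi$ vanishes at $s$ to order at least $p-1$, and its Taylor term of order $p-1$ is $\nabla\varphi$. The claim follows from the formulas for $D^{\pm}\phi$.
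\end{proof}

\subsection{}
\begin{lem}{lemtop}
For given $n$ and $k$ one has $F^pZ_n\subset\fa_s^kZ_n$ for $p\gg0$.
\end{lem}
\begin{proof}
By the Artin--Rees lemma it suffices to prove this for $C_n$ in place of $Z_n$. Let $J\subset\C[\fg]$ be the ideal generated by the invariants vanishing at $s$. A product of $n+1$ operators $\nu_i$ is zero on $C_n$, see~\S~\ref{supp}. Hence
$$(J^{k+n}\otimes E_n)^G\subset\fa_s^kC_n.$$

Set $R=\C[\fg]/J^{k+n}$, and let $I$ be the ideal of $Gs$. By Krull's intersection theorem, the support of the $G$-stable ideal $\bigcap_pI^pR$ does not meet $Gs$. This support is a closed $G$-stable subset of a fibre of $\fg\to\fg/\!/G$, and $Gs$ is the only closed orbit in this fibre. So $\bigcap_pI^pR=0$. The space $(R\otimes E_n)^G$ is finite-dimensional, and therefore $(I^pR\otimes E_n)^G=0$ for $p\gg0$. Since the charge is bounded on $E_n$, we get $F^pC_n\subset(J^{k+n}\otimes E_n)^G$ for $p\gg0$.
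\end{proof}

\section{Generators and simplicity}\label{sect3}
\subsection{}
\begin{thm}{thmgen}
Let $\fg$ be a reductive Lie algebra.

(i) The vertex algebra $\cV(\fg)$ is generated by $f$, $S^+$, $S^-$ and $\C[\fg]^G$.

(ii) The vertex algebra $\cV(\fg)$ is simple.
\end{thm}

\subsection{Proof of Theorem~\ref{thmgen}}
Let $W\subset Z$ be the vertex subalgebra generated by the vectors in (i), and let $\cW$ be its image in $\cV$. By~\S~\ref{cocycles}, $W$ contains $e$, $h$, $\bar S^{\pm}$ and all $D^{\pm}\phi$. We use induction on $\dim\fg$, the case $\fg=0$ being trivial.

\subsubsection{}\label{centre}
Suppose that the centre $\fz$ of $\fg$ is nonzero, and set $\fg'=[\fg,\fg]=\fz^{\perp}$. Then $\cV(\fg)=C(\fz)\otimes\cV(\fg')$, where $C(\fz)$ is the free field algebra generated by $X_u,Y_u,b_u,\partial c_u$, $u\in\fz$. Each $X_u$ is an invariant polynomial, and the other generators are obtained from it by $f_{(0)}$ and $D^{\pm}$. So $\cW$ contains $C(\fz)$, and hence it contains $f_{\fg'}$ and $S^{\pm}_{\fg'}$. Thus (i) for $\fg'$ gives (i) for $\fg$.

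Applying annihilation modes of $C(\fz)$, we see that each nonzero ideal of $\cV(\fg)$ meets $\cV(\fg')$ nontrivially. Thus (ii) for $\fg'$ gives (ii) for $\fg$.

From now on $\fg$ is semisimple and nonzero. For each semisimple $s\neq0$ the theorem holds for $\fl$, since $\fl\neq\fg$.

\subsubsection{}\label{proofi}
Fix a semisimple $s\neq0$. By Proposition~\ref{propsym} (i), the sum of the spaces $\sigma_p(W\cap F^pZ)$ is a vertex subalgebra of $\cV(\fl)$. By part (iii) of that proposition, it contains $f_{\fl}$, $\C[\fl]^L$ and $S^{\pm}_{\fl}=D^{\pm}_{\fl}e_{\fl}$. By induction,
\begin{equation}\label{eqonto}
\cV(\fl)=\bigoplus_p\sigma_p(W\cap F^pZ).
\end{equation}
Now part (ii) of the proposition gives $F^pZ_n\subset W_n+F^{p+1}Z_n+QC_n$ for each $p$. Starting from $Z_n=F^{-n}Z_n$, we obtain
$$Z_n=W_n+QC_n+F^pZ_n\quad\text{for all }p.$$

Set $M=\cV/\cW$. Each $M_n$ is a finitely generated $A$-module, and $M_n=\fa_sM_n$ by Lemma~\ref{lemtop}. By Nakayama's lemma the localization of $M_n$ at $\fa_s$ is zero. This holds for all $s\neq0$, so every $M_n$ is finite-dimensional. By Lemma~\ref{lemint} below, $M=0$. This proves (i).

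\subsubsection{}
Let $I\subset\cV$ be a nonzero ideal and let $\tilde I\subset Z$ be its preimage. We claim that $I_0\neq0$.

Assume the contrary and fix a semisimple $s\neq0$. By Proposition~\ref{propsym} (i) and~(\ref{eqonto}), the sum of the spaces $\sigma_p(\tilde I\cap F^pZ)$ is an ideal of $\cV(\fl)$. Its component of depth zero vanishes, so this ideal is zero by induction. Proposition~\ref{propsym} (ii) then gives $\tilde I_n\subset F^pZ_n+QC_n$ for all $p$. By Lemma~\ref{lemtop}, $I_n\subset\bigcap_k\fa_s^k\cV_n$, so the localization of $I_n$ at $\fa_s$ is zero by Krull's theorem. Hence all $I_n$ are finite-dimensional, which contradicts Lemma~\ref{lemint}.

So $I$ contains a nonzero homogeneous invariant $\phi$, say of degree $p$. The natural pairing on $\Sym^p(\fg)^G$ is nondegenerate. Choose an invariant $\phi'$ of degree $p$ whose pairing with $\phi$ is nonzero. Then $\phi'(Y)_{(p-1)}\phi$ is a nonzero multiple of $\vac$, and $I=\cV$. \qed

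\subsection{}
Both arguments rest on the absence of integrable modules at a negative level, which we use in the following form.

\begin{lem}{lemint}
Let $\fg\neq0$ and let $M$ be a nonzero graded $\widehat{\fsl}_2$-subquotient of $\cV$. Then some $M_n$ is infinite-dimensional.
\end{lem}
\begin{proof}
The lowest weight space of $M$ is a finite-dimensional $\fsl_2$-module killed by $f_{(1)}$. It contains a nonzero vector $v$ of some charge $\lambda\geq0$. By~(\ref{eqsl2}),
$$f_{(1)}e_{(-1)}^mv=m\bigl(\lambda+\tfrac12\dim\fg+m-1\bigr)e_{(-1)}^{m-1}v.$$
So the vectors $e_{(-1)}^mv$, $m\geq0$, are nonzero. They have the same depth and distinct weights.
\end{proof}

\subsection{Example: $\fg=\fsl_2$}
Here $\C[\fg]^G=\C[e]$. Theorem~\ref{thmgen} says that $\cV(\fsl_2)$ is the simple small $\cN=4$ superconformal algebra of central charge $-9$, studied in~\cite{A}.

\section{Strong generators}\label{sect4}
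\subsection{}
\begin{thm}{thmstrong}
Let $\fg$ be one of $\fgl_N$, $\fsl_N$, $\fso_{2n+1}$, $\fsp_{2n}$. Then $\cV(\fg)$ is strongly generated by $\cM(\phi_1),\ldots,\cM(\phi_r)$.

In particular, $\cV(\fsl_N)$ is strongly generated by the short multiplets of $\tr X^2,\ldots,\tr X^N$.
\end{thm}

\subsection{Proof of Theorem~\ref{thmstrong}}
The case of $\fsl_N$ follows from that of $\fgl_N$. Indeed, $\cV(\fgl_N)=C(\C)\otimes\cV(\fsl_N)$ by~\S~\ref{centre}. As basic invariants of $\fgl_N$ we take $\tr X$ and those of $\fsl_N$, and their multiplets lie in the first and the second factor respectively.

So let $\fg$ be $\fgl_N$, $\fso_{2n+1}$ or $\fsp_{2n}$, with the form $\tr(uv)$. In these cases $\C[\fg]^G$ is generated by the polynomials $\tr X^p$.

\subsubsection{}
For $t\geq0$ let $\fg_t$ be, respectively,
$$\fgl(N+t|t),\qquad\mathfrak{osp}(2n+1+2t|2t),\qquad\mathfrak{spo}(2n+2t|2t),$$
with the form $\str(uv)$. Thus $\fg_0=\fg$. The definitions of $\cF$, $Q$, $C$ and of the cocycles in~\S~\ref{cocycles} extend to $\fg_t$ by the sign rule.

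The standard module of $\fg_t$ is the sum of that of $\fg_{t-1}$ and a copy of $\C^{1|1}$ or $\C^{2|2}$. Choose an odd $y\in\fg_t$ with $y^2=0$ which is zero on the first summand and acyclic on the second. Then $\ad y$ is zero on $\fg_{t-1}$ and acyclic on $\fg_{t-1}^{\perp}$. Up to sign, $y$ acts on $\cF(\fg_t)$ as $x_{(0)}$ for $x=Qb_y$, and this operator anticommutes with $Q$. It kills $C(\fg_t)$. By Lemma~\ref{lemDS}, the DS functor gives a homomorphism of differential vertex algebras
$$\pi:C(\fg_t)\to C(\fg_{t-1}),$$
which sets the fields in $\fg_{t-1}^{\perp}$ to zero.

\subsubsection{The stable complex}\label{stable}
We call $\partial^kX$, $\partial^kY$, $\partial^kb$, $\partial^{k+1}c$ ($k\geq0$) {\em letters}. For $\fg=\fgl_N$ let $\cT$ be the span of the nonempty cyclic words in these letters, with Koszul signs. In the other two cases we also identify a word of length $m$ with $(-1)^m$ times the reversed word. Set $\bC=\Sym\cT$. Sending each word to the supertrace of the corresponding product of matrices, we get linear maps
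$$\ev_t:\bC\to C(\fg_t),\qquad \pi\circ\ev_t=\ev_{t-1}.$$

A Wick contraction joins or cuts supertraces, and an empty supertrace is a constant. So the image of $\ev_t$ is a vertex subalgebra. It is also $Q$-stable, because $j$ is a sum of supertraces and the undifferentiated $c$ drops out on $C(\fg_t)$.

In each fixed weight, $\ev_t$ is injective for $t\gg0$. To see this, restrict the fields to the subalgebra $\fgl_{N+t}$, $\fso_{2n+1+2t}$ or $\fsp_{2n+2t}$. In a fixed degree and large rank, there are no relations between traces other than those built into $\cT$, see~\cite{P}.

It follows that $\bC$ has a unique structure of a differential vertex algebra for which all $\ev_t$ are homomorphisms. The vectors~(\ref{eqM}) for $\phi=\tr X^p$ are cocycles in $\bC$. They lie in $\cT$ and are combinations of words with exactly $p$ letters.

\subsubsection{}
Filter $\bC$ by the number of letters. Modulo terms with fewer letters, $a_{(-1)}b$ is the product in $\Sym\cT$. The operator $Q$ raises the number of letters by at most one. The part $\delta$ which raises it comes from single contractions, so $\delta$ is the derivation of $\Sym\cT$ given by~(\ref{eqQ}). It preserves $\cT$.

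By Lemma~\ref{lemcyc} in the Appendix, $H(\cT,\delta)$ is spanned by the derivatives of the vectors in $\cM(\tr X^p)$, $p\geq1$. Hence these vectors generate the algebra $H(\bC,\delta)=\Sym H(\cT,\delta)$.

Let $v\in\bC$ be a $Q$-cocycle with at most $k$ letters. Its part with $k$ letters is $\delta$-closed, so it equals $P+\delta w$. Here $P$ is a polynomial in the above vectors and $w$ has $k-1$ letters. Let $\tilde P$ be the normally ordered version of $P$. Then $v-\tilde P-Qw$ is a cocycle with fewer than $k$ letters. By induction on $k$, the vertex algebra $H(\bC,Q)$ is strongly generated by the spaces $\cM(\tr X^p)$, $p\geq1$.

\subsubsection{}
The image of $H(\bC,Q)$ under $\ev_0$ is a vertex subalgebra of $\cV$. It contains $f$, $S^{\pm}$ and all $\tr X^p$, so it equals $\cV$ by Theorem~\ref{thmgen} (i). By~\S~\ref{dec},
$$\cV_{>0}=\sum_{p\geq1}\cM(\tr X^p)+\Dec\cV,$$
where $\cV_{>0}$ is the part of positive weight.

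Modulo $\Dec\cV$, the polynomial $\tr X^p$ is a linear combination of those $\phi_i$ which have degree $p$. The operators $f_{(0)}$ and $D^{\pm}$ are derivations of $\cV$ which do not lower the weight, so they preserve $\Dec\cV$. Therefore $\cM(\tr X^p)\subset\sum_i\cM(\phi_i)+\Dec\cV$. It remains to apply~\S~\ref{dec} again. \qed

\section{Dependence on the Weyl group}\label{sect5}
Let $\fh$ be a Cartan subalgebra of $\fg$ and let $\Delta$ be the set of roots.

\subsection{}
\begin{thm}{thmdual}
Let $\fg,\fg'$ be reductive Lie algebras with nondegenerate invariant forms. Suppose that an isometry $\fh\cong\fh'$ identifies their Weyl groups. Then there is an isomorphism $\cV(\fg)\cong\cV(\fg')$ which matches $f$ and $S^{\pm}$ and extends the Chevalley isomorphism $\C[\fg]^G\cong\C[\fg']^{G'}$.
\end{thm}

\subsection{Proof of Theorem~\ref{thmdual}}
We embed $\cV(\fg)$ into an algebra built from $\fh$. We then show that the images of the generators depend only on the root hyperplanes.

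\subsubsection{}\label{xi}
Take a regular $s\in\fh$, so that $\fl=\fh$ in Section~\ref{sect2}. Set
$$\widehat C=\bigoplus_n\varprojlim_pC_n/F^pC_n.$$
The products and $Q$ extend to $\widehat C$ by continuity. Wick's theorem holds there, with coefficients which are power series in $X-s$.

Fix an orthonormal basis $\varepsilon_1,\ldots,\varepsilon_r$ of $\fh$. By Lemma~\ref{lemgr} (i), $\widehat C_0$ is the ring of formal functions on $\fh$ at $s$. Let $\xi_i\in\widehat C_0$ be the invariant function which restricts to $(\varepsilon_i,-)$, and let $H_i$ be its Hessian on $\fg$.

At a point $\xi\in\fh$ one has $\nabla\xi_i=\varepsilon_i$. The operator $H_i$ is zero on $\fh$. By the equivariance of $\nabla\xi_i$, it acts on $\fg_\alpha$ as $\alpha(\varepsilon_i)/\alpha(\xi)$. Set
$$\rho_i=\frac12\sum_{\alpha\in\Delta}\frac{\alpha(\varepsilon_i)}{\alpha(\xi)},\qquad
\kappa_{ik}=\sum_{\alpha\in\Delta}\frac{\alpha(\varepsilon_i)\alpha(\varepsilon_k)}{\alpha(\xi)^2}
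=-2\frac{\partial\rho_k}{\partial\xi_i}.$$
Each summand is unchanged when $\alpha$ is rescaled, so these functions depend only on the root hyperplanes. The following identities hold on $\fh$, and hence near $s$ in $\fg$ by equivariance:
\begin{equation}\label{eqH}
\begin{array}{c}
(\nabla\xi_i,\nabla\xi_k)=\delta_{ik},\qquad H_i\nabla\xi_k=0,\qquad \tr H_i=2\rho_i,\\[3pt]
\tr(H_iH_k)=\kappa_{ik},\qquad \tr(dH_i\cdot H_k)=\frac12d\kappa_{ik}.
\end{array}
\end{equation}
For the last one, note that an invariant $1$-form vanishes on the root spaces at the points of $\fh$.

\subsubsection{}
Consider the cocycles $\chi_i=f_{(0)}\xi_i=(\nabla\xi_i,Y)$ and $\psi_i^{\pm}=D^{\pm}\xi_i$. By Wick's theorem and~(\ref{eqH}), the singular operator products between $\xi_i,\chi_i,\psi^{\pm}_i$ are
$$\chi_i(z)\xi_k(w)\sim\frac{\delta_{ik}}{z-w},\qquad
\psi_i^+(z)\psi_k^-(w)\sim\frac{\delta_{ik}}{(z-w)^2},$$
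$$\chi_i(z)\chi_k(w)\sim-\frac{\tr H_i(z)H_k(w)}{(z-w)^2}
\sim-\frac{\kappa_{ik}(w)}{(z-w)^2}-\frac{\partial\kappa_{ik}(w)}{2(z-w)}.$$
The other possible poles have coefficients containing $H_i\nabla\xi_k$ or $H_k\nabla\xi_i$, so they vanish. Further,
$$\chi_i(z)\partial\rho_k(w)\sim-\frac{\kappa_{ik}(w)}{2(z-w)^2}-\frac{\partial\kappa_{ik}(w)}{2(z-w)},\qquad
\partial\rho_i(z)\chi_k(w)\sim-\frac{\kappa_{ik}(w)}{2(z-w)^2}.$$
So the fields $\eta_i=\chi_i-\partial\rho_i$ commute with each other. We obtain a homomorphism $C(\fh)\to\widehat C$ which takes the $\varepsilon_i$-components of $X$, $Y$, $b$, $\partial c$ to the cocycles $\xi_i-\xi_i(s)$, $\eta_i$, $\psi_i^+$, $\psi_i^-$.

This homomorphism sends vectors of charge $p$ into $F^p\widehat C$. So it extends to the completion $\cA$ of $C(\fh)$, taken in each depth with respect to the charge. On the graded spaces it is the inclusion $C(\fh)\subset K$, which is a quasi-isomorphism for $x_{(0)}$ by Lemma~\ref{lemgr}. After the filtration degree is shifted by the ghost number, $Q$ becomes filtered with leading part $x_{(0)}$. In each depth the filtrations are complete and start in a finite degree. Hence $\cA\cong H(\widehat C,Q)$.

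We get a homomorphism $\iota:\cV(\fg)\to\cA$, which is injective by Theorem~\ref{thmgen} (ii). We keep the notation $\xi_i,\eta_i,\psi_i^{\pm}$ for the generators of $\cA$, and set $\chi_i=\eta_i+\partial\rho_i$.

\subsubsection{}
Let $\iota':\cV(\fg')\to\cA$ be constructed from the same $s$ and $\varepsilon_i$. The two Lie algebras have the same root hyperplanes, so they give the same $\rho_i$ and $\chi_i$. One has
$$\iota(\phi)=\phi|_{\fh}(\xi),\qquad \iota(S^{\pm})=\sum_i\xi_i\psi_i^{\pm},$$
and likewise for $\iota'$. By Theorem~\ref{thmgen} (i), it remains to show that the vector $v=\iota(f)-\iota'(f')$ is zero. Then $\iota$ and $\iota'$ have the same image.

By~(\ref{eqH}) one has $f_{(0)}\xi_i=\chi_i$, $f_{(1)}\xi_i=\rho_i$, and $f_{(m)}\xi_i=0$ for $m\geq2$. The modes of $f$ commute with each other and with $D^{\pm}$. Hence
$$f_{(1)}\psi_i^{\pm}=\sum_k\frac{\partial\rho_i}{\partial\xi_k}\psi_k^{\pm},\qquad
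f_{(1)}\chi_i=f_{(0)}\rho_i,$$
and $f_{(m)}$ kills $\psi_i^{\pm}$ and $\chi_i$ for $m\geq2$. The same formulas hold for $f'$. So $v$ commutes with the $\xi_i$, and therefore with the $\rho_i$. It follows that $v_{(m)}\psi_i^{\pm}=v_{(m)}\chi_i=0$ for $m\geq1$. By skew-symmetry,
$$(\xi_i)_{(m)}v=0\ \ (m\geq0),\qquad (\psi_i^{\pm})_{(m)}v=(\chi_i)_{(m)}v=0\ \ (m\geq1).$$

The first equations say that $v$ does not involve the $\eta_i$ or their derivatives. The equations with $\psi_i^{\pm}$ say that $v$ does not involve the odd generators. On such vectors $(\chi_i)_{(m)}$ is a nonzero multiple of the partial derivative with respect to $\partial^m\xi_i$. So $v$ is a function of the $\xi_i$. Since $v$ has depth two, $v=0$. \qed

\subsection{}
\begin{cor}{cordual}
One has $\cV(\fso_{2n+1})\cong\cV(\fsp_{2n})$. In particular, the Schur index
$$\int\prod_{k\geq1}\frac{\det(1-q^kg)^2}{\det(1-aq^{k-1/2}g)\det(1-a^{-1}q^{k-1/2}g)}\,dg$$
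is the same for the compact groups of types $B_n$ and $C_n$. Here $dg$ is the normalized Haar measure and the determinants are taken in the adjoint representation.
\end{cor}
\begin{proof}
After rescaling the forms, both Weyl groups are the group of signed permutations of an orthonormal basis. The isomorphism of Theorem~\ref{thmdual} matches homogeneous generators, so it preserves weight and charge. The integral is the supercharacter of $C(\fg)$, which equals that of $\cV(\fg)$.
\end{proof}

\section{Appendix}
We keep the notation of Section~\ref{sect4}.

\subsection{}
\begin{lem}{lemcyc}
The space $H(\cT,\delta)$ is spanned by the classes of $\partial^k\cM(\tr X^p)$, where $k\geq0$, $p\geq1$.
\end{lem}
\begin{proof}
For $\fso_{2n+1}$ and $\fsp_{2n}$ the complex $\cT$ is the space of coinvariants of an involution of the complex for $\fgl_N$. This involution is induced by the automorphism $u\mapsto-u^T$. So it suffices to treat $\fgl_N$.

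Let $B=\C[z]\otimes\Lambda[\theta_1,\theta_2]$, where $z$ is even of weight $1$ and the $\theta_i$ are odd of weight $\frac12$. Set
$$\Phi=\sum_{k\geq0}\frac{z^k}{k!}\,\partial^k(c+\theta_1X+\theta_2Y+\theta_1\theta_2b).$$
Formulas~(\ref{eqQ}) say that $\delta\Phi=\Phi^2$. The terms with the undifferentiated $c$ form a commutator and drop out of cyclic words. Hence $(\cT,\delta)$ is the graded dual of the Connes complex of the augmentation ideal of $B$. Words with $p$ letters correspond to cyclic chains of degree $p-1$.

The algebra $B$ is free supercommutative. Its reduced cyclic homology in degree $m$ is therefore $\bar\Omega^m/d\bar\Omega^{m-1}$, where $\bar\Omega$ is the positive weight part of its de Rham complex, see~\cite{Lo}, \S\S~3.2, 5.4. The complex $\bar\Omega$ is exact. Let $H^p$ be the part of $H(\cT,\delta)$ with $p$ letters, and let $\ch$ count dimensions with the factor $y^{2\cdot\mathrm{weight}}$. Then
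\begin{align*}
\sum_{p\geq1}u^p\ch H^p
&=\frac{u}{1+u}\left(\frac{(1+y)^2(1+uy^2)}{(1-y^2)(1-uy)^2}-1\right)\\
&=\sum_{p\geq1}u^py^p\,\frac{(p+1)+2py+(p-1)y^2}{1-y^2}.
\end{align*}
The $p$-th term is also the generating function of the $4p$ vectors~(\ref{eqM}) for $\phi=\tr X^p$ and their derivatives. These vectors are $\delta$-closed, being $Q$-cocycles with exactly $p$ letters. So it is enough to show that their classes are linearly independent.

Evaluate the words on $1\times1$ matrices; this kills the image of $\delta$. The vectors $\phi$, $D^+\phi$, $D^-\phi$, $D^+D^-\phi$ become
$$X^p,\qquad pX^{p-1}b,\qquad pX^{p-1}\partial c,\qquad p(p-1)X^{p-2}b\,\partial c+pX^{p-1}\partial Y.$$
The derivation $f_{(0)}$ takes $X$ to $Y$ and kills $Y,b,c$. So the vectors~(\ref{eqM}) have nonzero terms of top degree in the odd letters, proportional to
$$X^{p-k}Y^k,\qquad X^{p-1-k}Y^kb,\qquad X^{p-1-k}Y^k\partial c,\qquad X^{p-2-k}Y^kb\,\partial c.$$
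These $4p$ monomials have pairwise distinct multidegrees in $X,Y,b,c$. The operator $\partial$ preserves the multidegree, raises the weight, and is injective on polynomials without constant term. Hence all their derivatives are linearly independent.
\end{proof}

\end{document}
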